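\documentclass{article}
\usepackage{amsmath,amssymb,mathrsfs,geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\CC}{\mathscr{C}}
\newcommand{\QQ}{\mathscr{Q}}
\newcommand{\RR}{\mathscr{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cost}{\operatorname{cost}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}{Definition}[section]
\newenvironment{proof}[1][Proof]{\begin{trivlist}\item[\hskip\labelsep{\bfseries #1}]}{$\Box$\end{trivlist}}

\begin{document}
\begin{center}
\textbf{WELL-POSEDNESS OF THE 2D EULER EQUATIONS WITH UNBOUNDED VORTICITY\\ BY A TRANSPORT NOISE CONTINUOUS IN TIME}
\end{center}
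\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We show that stirring by a continuous Gaussian velocity field, with Ornstein--Uhlenbeck modes and arbitrarily small amplitude, makes the forced 2D Euler equations well posed among adapted solutions with vorticity in $L^p$, $p>2$. Earlier results of this kind required a noise white in time. The proof corrects a negative Sobolev norm, one scale after another, by perturbed test functions. It also covers generalized SQG equations, and gives Lipschitz dependence on the data and an inviscid limit at rate $\sqrt\nu$.
\end{abstract}

\section{Introduction}
The object of this paper is the equation
\begin{equation}\label{eq}
\partial_t\omega+(b+u)\cdot\nabla\omega=f,\qquad b=\B\omega:=-\nabla^\perp(-\Delta)^{-\frac{1+\gamma}{2}}\omega,\qquad\text{in }[0,T]\times\T^2,
\end{equation}
with initial condition
\begin{equation}\label{eq0}
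\omega(0)=\omega_0\in L^p(\T^2).
\end{equation}
Here $0<\gamma\le1$, $f$ is a given force and $u$ is a random divergence-free field (see Section \ref{field}). For $\gamma=1$, $\omega$ is the vorticity of an ideal fluid and $u$ represents the unresolved turbulent eddies. For $\gamma<1$ we get the generalized surface quasi-geostrophic (SQG) equations.

When $u=0$ and $\gamma=1$, solutions with bounded vorticity are unique by the theorem of Yudovich \cite{Y}. Vishik \cite{V} showed that, in the plane and with a force, uniqueness fails in $L^p$ for every $2<p<\infty$. Since the work of Flandoli, Gubinelli and Priola \cite{FGP} on linear transport, one has hoped to restore it by a random $u$. Coghi and Maurelli \cite{CM} achieved this for $p>3/2$ with Kraichnan's noise, which is rough in space and white in time. Jiao and Luo \cite{JL} reached all $p>1$, and Bagnara, Galeati and Maurelli \cite{BGM} treated generalized SQG equations.

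These proofs rest on the It\^o correction, which makes negative Sobolev norms dissipate; see also \cite{GGM}. A velocity that is a function of time has no such correction. Moreover, Rowan \cite{R} constructed time-correlated versions of Kraichnan's model in which its anomalous dissipation disappears at every positive correlation time. To our knowledge, it was open whether a random field with continuous paths can restore uniqueness below the class of Yudovich.

We prove that it can, for the Gaussian fields with power-law spectrum and power-law correlation times studied in \cite{CGHKV}. Every $p>2/\gamma$ is reached, which is the whole range where $b$ is H\"older continuous. The field is fixed: no correlation time is sent to zero.

We use the perturbed test function method of Papanicolaou, Stroock and Varadhan \cite{PSV}, in the form given to it by De Moor \cite{DM} for kinetic equations with unbounded velocities. Combining \cite{DV} with the moment method of Mellet \cite{Me}, he obtains correctors by inverting the Markov generator of the noise \emph{together with} the transport operator, and he corrects a quadratic functional in this way. We face a similar obstacle: the large eddies carry the small ones, and this transport is too strong to be left in the remainder. In our problem the small parameter is the size of the eddies, and all sizes are present at once. We therefore correct the $H^{-s}$ norm recursively over the dyadic scales, each time along the total velocity of the larger scales, $b$ included. The functional to be corrected, and the way its dissipation absorbs the nonlinearity, come from \cite{CM,GGM}.

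Let us mention some related works. Limits from Ornstein--Uhlenbeck fields to white noise are obtained in \cite{Fa,FP}. For such a limit in the Navier--Stokes equations, Debussche, Hug and M\'emin \cite{DHM} include the Stokes operator in the Poisson equation. Correctors carried by the larger scales appear in the deterministic construction of Armstrong and Vicol \cite{AV}. For linear transport by random fields that are not white in time, Colombo, Hess-Childs and Rowan \cite{CHR} prove uniqueness above a regularity threshold, and Fefferman and Mayboroda \cite{FM} prove anomalous dissipation in a kinematic model.

\section{Preliminaries and main result}
\subsection{Notations}
We fix $\gamma\in(0,1]$, $p\in(1,\infty)$ and two exponents $\alpha,\beta$ of the noise such that
\begin{equation}\label{H}
\alpha>0,\qquad\beta>\tfrac12,\qquad \mu:=1-\gamma+\tfrac2p<2\sigma,\quad\text{where }\sigma:=1-\alpha-\beta .
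\end{equation}
Thus $0<\mu<2\sigma<1$, $\alpha<1/2$ and $p>2$. We also fix
\begin{equation}\label{param}
0<\delta<\tfrac12\min(2\beta-1,\,2\sigma-\mu),\qquad s:=1-\sigma+\tfrac\delta2\in(\tfrac12,1),\qquad\text{an integer }n\ge\tfrac1{2\beta-1}.
\end{equation}

The torus $\T^2=\R^2/2\pi\Z^2$ carries its normalized measure, and $\omega_0$, $f$ and all unknowns have zero mean. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the scalar product and the norm of $L^2$, and we set
$$\|\theta\|_r:=\|(-\Delta)^{r/2}\theta\|,\qquad G:=(-\Delta)^{-s},\qquad\Gamma:=(-\Delta)^\beta .$$
The letters $J,K,L,N$ denote dyadic integers, and $\ell_K:=1+\log_2K$. We denote by $\theta_K$ and $\theta_{\le K}$ the Fourier projections of $\theta$ on $K/2<|k|\le K$ and on $|k|\le K$. We often use the norm
$$|\theta|_*:=\sum_JJ^{1-2s}\|\theta_J\|.$$
Since $\mu-1<1-2s<\sigma-s<0$, we have for every $\varepsilon>0$
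\begin{equation}\label{interp}
\|\theta\|_{\mu-1}\le C|\theta|_*,\qquad|\theta|_*\le C\|\theta\|,\qquad|\theta|_*^2\le\varepsilon\|\theta\|_{\sigma-s}^2+C_\varepsilon\|\theta\|_{-s}^2 .
\end{equation}

Let $S_K$ be the Fourier multiplier $\varphi(k/K)$, where $\varphi$ is smooth, radial, equal to $1$ on $|y|\le1/2$ and supported in $|y|\le1$. Let $P_K:=S_K-S_{K/2}$. The usual kernel bounds for multipliers supported in an annulus (see \cite[Chapter 2]{BCD}) give
\begin{gather}
\|P_K\B\omega\|_\infty\le CK^{\mu-1}\|\omega\|_{L^p},\qquad\|S_K\B\dv F\|_\infty\le CK^{\mu}\|F\|_{L^p},\label{bern}\\
\|e^{-r\Gamma}v_K\|_\infty\le Ce^{-crK^{2\beta}}\|v_K\|_\infty,\qquad r\ge0.\label{heat}
\end{gather}
We also use Bernstein's inequality $\|\nabla v\|_\infty\le CL\|v\|_\infty$ for trigonometric polynomials of degree at most $L$.

\subsection{The random velocity field}\label{field}
For each pair $\{k,-k\}$ in $\Z^2\setminus\{0\}$, let $e_k$ and $e_{-k}$ be the two fields $\sqrt2\,\frac{k^\perp}{|k|}\cos(k\cdot x)$ and $\sqrt2\,\frac{k^\perp}{|k|}\sin(k\cdot x)$. Let $(\mathcal F_t)$ be a complete right-continuous filtration and $(W_k)$ independent $(\mathcal F_t)$-Brownian motions. Given an amplitude $a>0$, we set
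$$u(t):=\sum_k\eta_k(t)e_k,\qquad\dd\eta_k=-|k|^{2\beta}\eta_k\,\dd t+\sqrt2\,|k|^\beta a_k\,\dd W_k,\qquad a_k:=a|k|^{-1-\alpha}.$$
The $\eta_k(0)$ are independent, $\mathcal F_0$-measurable and of law $\mathcal N(0,a_k^2)$. The field $u$ is then a stationary Markov process with generator
$$M=\sum_k|k|^{2\beta}(a_k^2\partial_k^2-\eta_k\partial_k),\qquad\partial_k:=\partial/\partial\eta_k .$$

The variance of $u_K(t,x)$ is at most $CK^{-2\alpha}$, and that of its increments is at most $CK^{-2\alpha}(K^{2\beta}|t-t'|+K^2|x-x'|^2)$. Dudley's bound and Gaussian concentration give, for all $j\ge1$,
\begin{equation}\label{gauss}
\E\sup_{t\le T}\|u_K(t)\|_\infty^j\le C_j\big(K^{-\alpha}\ell_K^{1/2}\big)^j .
\end{equation}
Summing this bound with $j=4$, we see that
$$\Theta(t):=\sup_KK^\alpha\ell_K^{-1}\|u_K(t)\|_\infty$$
is almost surely bounded on $[0,T]$. In particular $u$ is continuous in $(t,x)$, and H\"older continuous in $x$ of any order less than $\alpha$.

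\subsection{Solutions and the viscous equation}
The data $\omega_0\in L^p$ and $f\in L^1(0,T;L^p)$ are deterministic.

\begin{definition}
A solution of \eqref{eq}--\eqref{eq0} is an $(\mathcal F_t)$-adapted process whose paths almost surely belong to $C([0,T];H^{-1})\cap L^\infty(0,T;L^p)$, start from $\omega_0$, and satisfy $\partial_t\omega+\dv((u+\B\omega)\omega)=f$ in the sense of distributions.
\end{definition}
Such paths are weakly continuous in $L^p$ and continuous in $H^{-s}$. We approximate them by solutions of
\begin{equation}\label{visc}
\partial_t\omega+(u+\B\omega)\cdot\nabla\omega=\nu\Delta\omega+f,\qquad\omega(0)=\omega_0 .
\end{equation}

\begin{prop}\label{viscous}
For $\nu>0$, \eqref{visc} has a unique solution with paths in $C([0,T];L^p)$. It is adapted to the filtration of $u$ and, with $m_0:=\|\omega_0\|_{L^p}+\|f\|_{L^1L^p}$,
\begin{equation}\label{apriori}
\sup_{t\le T}\|\omega(t)\|_{L^p}\le m_0,\qquad\nu\int_0^T\|\nabla\omega\|^2\,\dd t\le m_0^2 .
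\end{equation}
\end{prop}
\begin{proof}
Fix a path of $u$. It is bounded, and $\|\B\omega\|_\infty\le C\|\omega\|_{L^p}$ by \eqref{bern}. Hence Duhamel's formula defines a contraction in $C([0,t_0];L^p)$ for small $t_0$. The drift is divergence-free, so the standard $L^p$ and energy estimates give \eqref{apriori} and global existence. The solution at time $t$ is a continuous function of $u|_{[0,t]}$, so it is adapted.
\end{proof}

\subsection{Main result}
\begin{theorem}\label{main}
Assume \eqref{H} and \eqref{param}, and let $a>0$, $T>0$.
\begin{enumerate}
\item[(i)] For all $\omega_0\in L^p$ and $f\in L^1(0,T;L^p)$, problem \eqref{eq}--\eqref{eq0} has a solution $\omega$, and any two solutions coincide almost surely. This solution is adapted to the augmented filtration of $u$, and $\|\omega(t)\|_{L^p}\le m_0$.
\item[(ii)] For all $\varepsilon>0$ and $m>0$ there is a constant $C$ with the following property. Let $\|\omega_0\|_{L^p},\|\omega_0'\|_{L^p},\|f\|_{L^1L^p}\le m$, and let $\omega'$ be the solution with datum $\omega_0'$, force $f$ and viscosity $\nu\in[0,1]$. Then, with probability at least $1-\varepsilon$,
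$$\sup_{t\le T}\|\omega'(t)-\omega(t)\|_{-s}\le C\big(\|\omega_0'-\omega_0\|_{-s}+\sqrt\nu\big).$$
\end{enumerate}
\end{theorem}

\noindent\textbf{Remark} For the Euler equations, the last condition in \eqref{H} reads $\alpha+\beta<1-1/p$. It can be met for every $p>2$ by taking $\alpha$ small and $\beta$ close to $1/2$. As $s<1$, the estimate in (ii) controls the velocity in $L^2$. For $\gamma<1$, \eqref{H} can be met in the same way whenever $p>2/\gamma$.\\

\noindent\textbf{Remark} Although \eqref{eq} makes sense for each path of $u$, we prove uniqueness only among adapted solutions. We do not treat $\beta\le1/2$, nor the range $p\le2$ that white noise reaches, and we do not claim that \eqref{H} is necessary.\\

\noindent\textbf{Notation} We write $X\lesssim Y$ for $X\le CY$. For quantities attached to a scale $K$, we write $X\preceq Y$ for $X\le C\ell_K^CY$. The constants may depend on the parameters of the theorem and on the radius $R$ introduced below. They never depend on $K$, on the cutoff $N$, or on the viscosity.

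\section{The generator}
Our test functions are quadratic forms $\langle\theta,\Phi\theta\rangle$, where $\Phi$ is a symmetric operator. For a divergence-free field $v$, we set
$$T_v:=v\cdot\nabla,\qquad A_v\Phi:=T_v\Phi-\Phi T_v .$$
Since $T_v$ is skew-symmetric, $A_v\Phi$ is symmetric, and $\langle\theta,A_v\Phi\,\theta\rangle$ is the derivative of $\langle\theta,\Phi\theta\rangle$ along $\partial_t\theta=-T_v\theta$. We have $[A_v,A_{v'}]=A_{[v,v']}$, where $[v,v']:=v\cdot\nabla v'-v'\cdot\nabla v$ is again divergence-free.

\begin{definition}\label{word}
A field of level $K$ is a real divergence-free trigonometric polynomial of degree at most $(n+2)K$. A word of length $j$ is an operator $\Psi=A_{v_j}\cdots A_{v_1}G$, given together with levels $K_1\le\dots\le K_j$ for the fields $v_1,\dots,v_j$. Its level is $K_j$ and its weight is
$$[\Psi]:=\prod_{i=1}^jC_0\,i^2K_i\|v_i\|_\infty ,$$
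where $C_0\ge1$ is a constant fixed in Appendix A. The operator $G$ is the word of length $0$ and has weight $1$.
\end{definition}

For a sum or an integral of words, $[\Psi]$ denotes the total weight of the representation at hand. Similarly, let $\CC$ be a sum or an integral of compositions of at most three operations $A_v$ of level $K$. We denote by $\cost(\CC)$ the total of the corresponding products $\prod K\|v\|_\infty$. If $\Psi$ consists of words of level at most $K$ and length at most $2\ell_K$, then
\begin{equation}\label{rule}
[\CC\Psi]\preceq\cost(\CC)\,[\Psi].
\end{equation}

\begin{lemma}\label{words}
Every word $\Psi$ satisfies
\begin{equation}\label{w1}
|\langle\theta,\Psi\theta\rangle|\le[\Psi]\,\|\theta\|_{-s}^2,\qquad\|\nabla\Psi\theta\|\lesssim[\Psi]\,|\theta|_* .
\end{equation}
If $\Psi$ has positive length and level $K$, then for $J'\le J$
\begin{equation}\label{w2}
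|\langle\theta_J,\Psi\theta_{J'}\rangle|\lesssim[\Psi]\,\frac{J'^{\,1-2s}}{\max(J,K)}\,\|\theta_J\|\,\|\theta_{J'}\|,
\end{equation}
and
\begin{equation}\label{w3}
|\langle\theta,\Psi\theta\rangle|\lesssim[\Psi]\,K^{-2\sigma+\delta}\,|\theta|_*^2 .
\end{equation}
\end{lemma}
\begin{proof}
See Appendix A.
\end{proof}

We call \emph{good test function} a finite sum $\Phi(u,b)$ of fixed words multiplied by real polynomials in finitely many Fourier coefficients of $u$ and $b$. We write $\partial_b\Phi\cdot h$ for its derivative with respect to $b$ in the direction $h$. With $V_K:=u_{\le K}+S_Kb$, we define
$$\mathscr L_K\Phi:=M\Phi+\partial_b\Phi\cdot h+A_{V_K}\Phi .$$
Here the divergence-free field $h$ is a parameter, which stands for the time derivative of $b$.

\begin{prop}\label{ito}
Let $b$ be an adapted divergence-free field with absolutely continuous Fourier coefficients and $\partial_tb=h+h'$. Let $\theta$ be adapted, with paths in $C([0,T];H^{-1})\cap L^\infty(0,T;L^2)$, and assume that $\partial_t\theta+V_N\cdot\nabla\theta=F\in L^1(0,T;H^{-1})$. Then, for every good test function $\Phi$,
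\begin{align*}
\dd\langle\theta,\Phi\theta\rangle={}&\big(\langle\theta,\mathscr L_N\Phi\,\theta\rangle+\langle\theta,(\partial_b\Phi\cdot h')\theta\rangle+2\langle F,\Phi\theta\rangle\big)\dd t\\
&+\sum_k\sqrt2\,|k|^\beta a_k\langle\theta,\partial_k\Phi\,\theta\rangle\,\dd W_k .
\end{align*}
\end{prop}
\begin{proof}
By \eqref{interp} and \eqref{w1}, a fixed word $\Psi$ maps $L^2$ to $H^1$. Hence $\langle\theta,\Psi\theta\rangle$ is absolutely continuous in time, with derivative $2\langle\partial_t\theta,\Psi\theta\rangle=\langle\theta,A_{V_N}\Psi\,\theta\rangle+2\langle F,\Psi\theta\rangle$. It remains to apply the finite-dimensional It\^o formula to the coefficients.
\end{proof}

\section{The corrected generator}
In this section, we construct a good test function $\Phi_N$ close to $G$ for which $\mathscr L_N\Phi_N$ is dissipative. All estimates are deterministic. They are stated at a point $(u,b,h)$ such that, for all $K\le N$,
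\begin{equation}\label{B}
\|u_K\|_\infty\le RK^{-\alpha}\ell_K,\qquad\|P_Kb\|_\infty\lesssim K^{\mu-1},\qquad\|S_Kh\|_\infty\lesssim K^\mu .
\end{equation}
In particular $\|V_K\|_\infty\lesssim1$. The small parameter at scale $K$ is
$$\varrho_K:=K^{1-2\beta}\le K^{-2\delta}.$$
It is the ratio between the correlation time of $u_K$ and the time needed to cross one of its eddies. Note that $K^{2\sigma}=K^{1-2\alpha}\varrho_K$.

\subsection{Formal derivation of the corrections}
Suppose that $\Phi$ has been corrected for the scales up to $K/2$, and write $V:=V_{K/2}$. The next shell produces the term $A_{u_K}\Phi$, of weight about $K^{1-\alpha}$. The dissipation that we expect at this scale is only $K^{2\sigma}$, so this term must be cancelled. We add a correction $A_\zeta\Phi$. The usual choice $M\zeta=-u_K$ leaves the term $A_{[V,\zeta]}\Phi$, of weight $K^{2\sigma+\alpha}$, which is still too large. Following \cite{DM}, we invert the generator and the transport together:
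\begin{equation}\label{cell}
M\zeta+[V,\zeta]=-u_K .
\end{equation}
For constant $V$ the solution is $\int_0^\infty(e^{-r\Gamma}u_K)(x+rV)\,\dd r$, an integral along the free flight. In general we solve \eqref{cell} by a truncated Dyson series.

The leading term that remains is $A_{u_K}A_{\Gamma^{-1}u_K}\Phi$, of the critical weight $K^{2\sigma}$. A second correction replaces it by its mean $D_K\Phi$, where
$$D_K:=\sum_{K/2<|k|\le K}a_k^2|k|^{-2\beta}A_{e_k}^2,\qquad\cost(D_K)\lesssim K^{2\sigma}.$$
The sum of the $D_KG$ provides the dissipation. The terms $D_K(\Phi-G)$ are small if the corrections start at a large scale $K_0$. All the other terms gain a power of $K$, and \eqref{w3} disposes of them.

\subsection{Preliminaries on the averaged operator}
We say that an operator has \emph{width} at most $w$ if its Fourier matrix vanishes at the pairs $(q,q')$ with $|q-q'|>w$.

\begin{lemma}\label{avg}
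The operation $D_K$ does not increase the width. There are $c_0,c>0$, independent of $K_0$, such that for all $N\ge K_0$ and $\theta\in L^2$
$$\sum_{K_0<K\le N}\langle\theta,D_KG\,\theta\rangle\le-2c_0\|\theta\|_{\sigma-s}^2+C_{K_0}\|\theta\|_{-s}^2+CN^{-c}\|\theta\|^2 .$$
\end{lemma}
\begin{proof}
See Appendix A.
\end{proof}

\subsection{The correctors $\zeta_K$ and $\QQ_K$}
We fix $K\ge2$ and keep the notation $V=V_{K/2}$. With $b$ held fixed, we define
$$\zeta^0_K:=\Gamma^{-1}u_K,\qquad\zeta^{i+1}_K:=\int_0^\infty e^{rM}[V,\zeta^i_K]\,\dd r,\qquad\zeta_K:=\sum_{i=0}^n\zeta_K^i .$$
Each $\zeta_K^i$ is linear in $u_K$ and polynomial in $(u_{\le K/2},S_{K/2}b)$. The integrals therefore converge exponentially, and $M\zeta_K^{i+1}=-[V,\zeta_K^i]$. Summing over $i$, we get
\begin{equation}\label{zeta}
M\zeta_K+[V,\zeta_K]=-u_K+[V,\zeta_K^n].
\end{equation}
All these fields have level $K$. The second corrector is
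$$\QQ_K:=\int_0^\infty A_{e^{-r\Gamma}u_K}A_{e^{-r\Gamma}\zeta_K^0}\,\dd r-\sum_{K/2<|k|\le K}\frac{a_k^2}{2|k|^{4\beta}}A_{e_k}^2 .$$
The coefficient of $A_{e_k}A_{e_l}$ in $\QQ_K$ is $(\eta_k\eta_l-a_k^2\mathbf 1_{k=l})\,|l|^{-2\beta}(|k|^{2\beta}+|l|^{2\beta})^{-1}$, so that
\begin{equation}\label{Q}
M\QQ_K=D_K-A_{u_K}A_{\zeta_K^0}.
\end{equation}
We set $\CC_K:=A_{\zeta_K}+\QQ_K$.

\begin{prop}\label{corr}
Under \eqref{B}, we have for $0\le i\le n$
\begin{equation}\label{c1}
K\|\zeta_K^i\|_\infty\preceq K^{-\alpha}\varrho_K^{\,i+1},\qquad\cost(\QQ_K)\preceq K^{-2\alpha}\varrho_K^2,\qquad\cost(\CC_K)\preceq K^{-\alpha}\varrho_K .
\end{equation}
Moreover, for every divergence-free $h'$,
\begin{equation}\label{c2}
\cost(\partial_b\CC_K\cdot h')\preceq K^{-\alpha}\varrho_K^2\|S_{K/2}h'\|_\infty,\qquad
\cost(\partial_k\CC_K)\preceq\begin{cases}K^{-\alpha}\varrho_K^2&\text{if }|k|\le K/2,\\ \varrho_K&\text{if }K/2<|k|\le K,\end{cases}
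\end{equation}
and $\partial_k\CC_K=0$ if $|k|>K$.
\end{prop}
\begin{proof}
Let $\tilde u$ be an independent copy of the Ornstein--Uhlenbeck dynamics, started from $0$, and let $\tilde\E$ be the corresponding expectation. Set
$$\tilde V(r):=e^{-r\Gamma}u_{\le K/2}+\tilde u_{\le K/2}(r)+S_{K/2}b .$$
The Markov property and the independence of the shells give, by induction on $i$,
\begin{equation}\label{dyson}
\zeta_K^i=\tilde\E\int_{0<r_1<\dots<r_i<r}\big[\tilde V(r_1),\big[\dots[\tilde V(r_i),e^{-r\Gamma}u_K]\dots\big]\big]\,\dd r_1\cdots\dd r_i\,\dd r .
\end{equation}
The stationary field has the law of $\tilde u(r)$ plus an independent centered field. By Jensen's inequality and \eqref{gauss}, the moments of $\|\tilde u_{\le K/2}(r)\|_\infty$ are thus bounded uniformly in $r$ and $K$. With \eqref{heat} and \eqref{B}, this gives $\tilde\E\|\tilde V(r)\|_\infty^j\lesssim1$ for $j\le n$.

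By Bernstein's inequality, each bracket in \eqref{dyson} multiplies the sup norm by at most $CK\|\tilde V\|_\infty$. H\"older's inequality and \eqref{heat} then yield
$$\|\zeta_K^i\|_\infty\lesssim K^i\|u_K\|_\infty\int_0^\infty r^ie^{-crK^{2\beta}}\dd r\lesssim K^{-1}\varrho_K^{\,i+1}\|u_K\|_\infty .$$
In the same way,
$$\cost(\QQ_K)\lesssim K^{2-4\beta}\Big(\|u_K\|_\infty^2+\sum_{K/2<|k|\le K}a_k^2\Big).$$
This proves \eqref{c1}.

A derivative in $b$, or in $\eta_k$ with $|k|\le K/2$, acts only on the terms \eqref{dyson} with $i\ge1$. It replaces one factor $\tilde V(r_l)$ by $S_{K/2}h'$, or by $e^{-r_l\Gamma}e_k$. A derivative in $\eta_k$ with $K/2<|k|\le K$ replaces one factor $u_K$ by $e_k$, in \eqref{dyson} or in $\QQ_K$. The same estimates then give \eqref{c2}.
\end{proof}

\subsection{Definition of the corrections}
Let $K_0$ be a dyadic integer, to be chosen in Proposition \ref{small}. We set
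$$\Phi_{K_0}:=G,\qquad\Psi_K:=\CC_K\Phi_{K/2},\qquad\Phi_K:=\Phi_{K/2}+\Psi_K\qquad(K>K_0).$$
These are good test functions, and $\Phi_K$ does not depend on the $\eta_k$ with $|k|>K$. Each step adds at most two fields of level $K$. Hence $\Psi_K$ consists of words of level $K$ and length at most $2\log_2K$, and it has width at most $4(n+2)K$.

\begin{prop}\label{Phi}
Under \eqref{B}, with constants independent of $K_0$,
\begin{equation}\label{p1}
[\Phi_K]\lesssim1,\qquad[\Psi_K]\preceq K^{-2\delta},\qquad[\partial_k\Phi_K]\preceq|k|^{1-2\beta},\qquad[\partial_b\Phi_K\cdot h']\lesssim\sup_L\|S_Lh'\|_\infty .
\end{equation}
\end{prop}
\begin{proof}
By \eqref{rule} and \eqref{c1}, applying $1+\CC_K$ multiplies the weight by at most $1+C\ell_K^CK^{-2\delta}$. The product of these factors over all $K$ converges, which gives the first two bounds. For either derivative $\partial$, we have
$$\partial\Phi_K=(1+\CC_K)\,\partial\Phi_{K/2}+(\partial\CC_K)\Phi_{K/2},$$
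so that $[\partial\Phi_K]\lesssim\sum_{L\le K}\ell_L^C\cost(\partial\CC_L)$. We conclude with \eqref{c2}. For $\partial_k$, only the scales $L\ge|k|$ contribute.
\end{proof}

\begin{prop}\label{small}
One can choose $K_0$, depending on $R$ but not on $N$, so that under \eqref{B}
\begin{gather}
\tfrac12\|\theta\|_{-s}^2\le\langle\theta,\Phi_N\theta\rangle\le\tfrac32\|\theta\|_{-s}^2,\label{coer}\\
\sum_{K_0<L<K\le N}|\langle\theta,D_K\Psi_L\,\theta\rangle|\le c_0\|\theta\|_{\sigma-s}^2 .\label{DPsi}
\end{gather}
\end{prop}
\begin{proof}
For large $K_0$, \eqref{coer} follows from \eqref{w1} and \eqref{p1}.

For \eqref{DPsi}, we fix $L$ and set $x_J:=J^{\sigma-s}\|\theta_J\|$. The words of $\Psi_L$ have length at most $2\ell_L$. Hence $D_K\Psi_L$ has level $K$ and weight at most $CK^{2\sigma}\ell_L^4[\Psi_L]$, with no logarithm of $K$. Since $0<2\sigma<1$, we have $\sum_KK^{2\sigma}/\max(J,K)\lesssim J^{2\sigma-1}$. Then \eqref{w2} and the definition of $s$ give, for $J'\le J$,
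\begin{align*}
\sum_{K>L}|\langle\theta_J,D_K\Psi_L\,\theta_{J'}\rangle|&\lesssim\ell_L^4[\Psi_L]\,J^{2\sigma-1}J'^{\,1-2s}\|\theta_J\|\,\|\theta_{J'}\|\\
&=\ell_L^4[\Psi_L]\,(J/J')^{\delta/2}x_Jx_{J'} .
\end{align*}
By Lemma \ref{avg}, $D_K\Psi_L$ has width at most $4(n+2)L$. The left-hand side thus vanishes unless $J/J'\le CL$. Summing over the remaining pairs, and using the symmetry of $D_K\Psi_L$, we get
$$\sum_{K>L}|\langle\theta,D_K\Psi_L\,\theta\rangle|\lesssim\ell_L^4[\Psi_L]\,L^{\delta/2}\sum_Jx_J^2\lesssim\ell_L^CL^{-3\delta/2}\|\theta\|_{\sigma-s}^2 .$$
The sum of the last coefficients over $L>K_0$ tends to $0$ as $K_0\to\infty$.
\end{proof}
From now on $K_0$ is fixed, and the constants may depend on it.

\subsection{Estimate of the generator}
\begin{prop}\label{gen}
Under \eqref{B}, for all $N\ge K_0$ and $\theta\in L^2$,
$$\langle\theta,\mathscr L_N\Phi_N\,\theta\rangle\le-c_0\|\theta\|_{\sigma-s}^2+C|\theta|_*^2+C\|\theta\|_{-s}^2+CN^{-c}\|\theta\|^2 .$$
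\end{prop}
\begin{proof}
{\em Step 1: a recursion.} Set $\RR_K:=\mathscr L_K\Phi_K$, so that $\RR_{K_0}=A_{V_{K_0}}G$. For $K>K_0$, write $\Phi=\Phi_{K/2}$ and $V=V_{K/2}$. Then $V_K=V+u_K+P_Kb$ and $\Phi_K=(1+\CC_K)\Phi$. The product rule gives
\begin{align*}
\RR_K={}&(1+\CC_K)\RR_{K/2}+\big(M\CC_K+[A_V,\CC_K]+\partial_b\CC_K\cdot h\big)\Phi\\
&+(A_{u_K}+A_{P_Kb})(1+\CC_K)\Phi+2\sum_{|k|\le K/2}|k|^{2\beta}a_k^2\,(\partial_k\CC_K)\,\partial_k\Phi .
\end{align*}
By \eqref{zeta} and \eqref{Q},
$$M\CC_K+[A_V,\CC_K]=-A_{u_K}+A_{[V,\zeta_K^n]}+D_K-A_{u_K}A_{\zeta_K^0}+[A_V,\QQ_K].$$
Therefore
\begin{equation}\label{rec}
\RR_K=\RR_{K/2}+D_K\Phi_{K/2}+E_K,\qquad E_K:=\sum_{i=1}^7\tau_i,
\end{equation}
where
\begin{gather*}
\tau_1:=A_{[V,\zeta_K^n]}\Phi,\qquad\tau_2:=[A_V,\QQ_K]\Phi,\qquad\tau_3:=A_{u_K}(\CC_K-A_{\zeta_K^0})\Phi,\\
\tau_4:=A_{P_Kb}(1+\CC_K)\Phi,\qquad\tau_5:=(\partial_b\CC_K\cdot h)\Phi,\\
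\tau_6:=2\sum_{|k|\le K/2}|k|^{2\beta}a_k^2\,(\partial_k\CC_K)\,\partial_k\Phi,\qquad\tau_7:=\CC_K\RR_{K/2}.
\end{gather*}
We regard every field in this list that acts on $\Phi$, $\partial_k\Phi$ or $\RR_{K/2}$ as a field of level $K$. Each $\tau_i$ then consists of words of level $K$. By induction, the words of $\RR_K$ and $E_K$ have length at most $2\ell_K$, so that \eqref{rule} applies.

{\em Step 2: the weights.} We use \eqref{B}, \eqref{c1}, \eqref{c2} and \eqref{p1}. By the choice of $n$,
$$[\tau_1]\preceq K^{1-\alpha}\varrho_K^{\,n+1}\le1 .$$
Next,
$$[\tau_2]+[\tau_3]\preceq K^{1-2\alpha}\varrho_K^2=K^{2\sigma}\varrho_K,\qquad[\tau_4]+[\tau_5]\preceq K^\mu .$$
Since $\alpha<1/2$,
$$[\tau_6]\preceq K^{-\alpha}\varrho_K^2\sum_{|k|\le K}|k|^{-1-2\alpha}\lesssim K^{1-3\alpha}\varrho_K^2\le K^{2\sigma}\varrho_K .$$
By \eqref{param}, these six weights are all $\preceq K^{2\sigma-2\delta}$. We also have $[D_K\Phi]\preceq K^{2\sigma}$, so \eqref{rec} gives
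$$[\RR_K]\le(1+C\ell_K^CK^{-2\delta})[\RR_{K/2}]+C\ell_K^CK^{2\sigma}.$$
Iterating, we find $[\RR_K]\preceq K^{2\sigma}$, and hence $[\tau_7]\preceq K^{2\sigma-2\delta}$. By \eqref{w3},
\begin{equation}\label{err}
\sum_{K_0<K\le N}|\langle\theta,E_K\theta\rangle|\lesssim\sum_K\ell_K^CK^{-\delta}\,|\theta|_*^2\lesssim|\theta|_*^2 .
\end{equation}

{\em Step 3: summation.} Summing \eqref{rec} over $K$, we obtain
$$\RR_N=A_{V_{K_0}}G+\sum_{K_0<K\le N}D_KG+\sum_{K_0<L<K\le N}D_K\Psi_L+\sum_{K_0<K\le N}E_K .$$
The four terms are estimated by \eqref{w1}, Lemma \ref{avg}, \eqref{DPsi} and \eqref{err}, in this order.
\end{proof}

\section{Uniform bound in $H^{-s}$}
Let $\omega$ and $\omega'$ be solutions with the same force $f$ and with viscosities $\nu,\nu'\in[0,1]$. For a positive viscosity we mean the solution of Proposition \ref{viscous}. Assume that $\|\omega_0\|_{L^p},\|\omega'_0\|_{L^p},\|f\|_{L^1L^p}\le m$. We set $\theta:=\omega'-\omega$ and, for $R\ge1$,
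$$\tau:=T\wedge\inf\{t:\ \Theta(t)+\|\omega(t)\|_{L^p}+\|\omega'(t)\|_{L^p}>R\}.$$
This is a stopping time. On $\{\tau>0\}$, the quantity in braces is at most $R$ on $[0,\tau]$, by lower semicontinuity.

\begin{prop}\label{stab}
There are $c>0$ and $C=C(R,m)$ such that, for all $\lambda>0$ and all $N\ge K_0$ with $\nu N\le1$,
$$\PP\Big(\tau=T,\ \sup_{t\le T}\|\theta(t)\|_{-s}>\lambda\Big)\le\frac C{\lambda^2}\Big(\|\theta(0)\|_{-s}^2+\nu+\nu'+N^{-c}\Big).$$
\end{prop}
\begin{proof}
Let $b:=\B\omega$. Then $\partial_tb=h+\B f$, where
$$h:=-\B\dv((u+b)\omega)+\nu\Delta b .$$
For $t<\tau$, \eqref{bern} and Bernstein's inequality give $\|P_Kb\|_\infty\lesssim K^{\mu-1}$ and $\|S_Kh\|_\infty\lesssim K^\mu+\nu K^{1+\mu}$. As $\nu N\le1$, condition \eqref{B} holds. We also have $\|S_K\B f\|_\infty\lesssim\|f\|_{L^p}$ and $\|u+b-V_N\|_\infty\lesssim N^{-c}$.

The difference solves $\partial_t\theta+V_N\cdot\nabla\theta=F$, where
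$$F:=-\dv(\omega'\,\B\theta)-\dv((u+b-V_N)\theta)+\nu'\Delta\omega'-\nu\Delta\omega .$$
By H\"older's inequality, the embedding $H^{2/p}\subset L^{2p/(p-2)}$ and \eqref{interp},
$$\|\omega'\B\theta\|\lesssim\|\B\theta\|_{2/p}=\|\theta\|_{\mu-1}\lesssim|\theta|_* .$$
Let $g:=\nu\|\nabla\omega\|+\nu'\|\nabla\omega'\|$, where a term is omitted if its viscosity is zero. Since $\|\theta\|\le R$, we have, for $t<\tau$,
$$\|F\|_{-1}\lesssim|\theta|_*+N^{-c}+g .$$
Moreover $\int_0^Tg^2\,\dd t\lesssim\nu+\nu'$ by \eqref{apriori}.

We apply Proposition \ref{ito} to $Y:=\langle\theta,\Phi_N\theta\rangle$, with $h'=\B f$. By \eqref{w1} and \eqref{p1},
$$|\langle F,\Phi_N\theta\rangle|\lesssim\|F\|_{-1}|\theta|_*,\qquad|\langle\theta,(\partial_b\Phi_N\cdot\B f)\theta\rangle|\lesssim\|f\|_{L^p}\|\theta\|_{-s}^2 .$$
By Proposition \ref{gen}, the drift of $Y$ is thus at most
$$-c_0\|\theta\|_{\sigma-s}^2+C|\theta|_*^2+C(1+\|f\|_{L^p})\|\theta\|_{-s}^2+C(g^2+N^{-c}).$$
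We absorb $C|\theta|_*^2$ by means of \eqref{interp}, and we use \eqref{coer}. This yields, up to time $\tau$,
$$\dd Y\le C_1(1+\|f\|_{L^p})\,Y\,\dd t+C(g^2+N^{-c})\,\dd t+\dd\mathcal M .$$
Here $\mathcal M$ is a finite sum of stochastic integrals whose integrands are bounded on $[0,\tau)$. Its stopped version is therefore a martingale.

Multiply $Y$ by the deterministic factor $\exp(-C_1\int_0^t(1+\|f\|_{L^p})\,\dd r)$, which is bounded below in terms of $m$ and $T$. The event $\{\tau>0\}$ belongs to $\mathcal F_0$. For every stopping time $\rho\le\tau$, optional stopping and \eqref{coer} then give
$$\E\big[\mathbf 1_{\tau>0}\|\theta(\rho)\|_{-s}^2\big]\lesssim\|\theta(0)\|_{-s}^2+\nu+\nu'+N^{-c}.$$
The result follows by taking $\rho=\tau\wedge\inf\{t:\|\theta(t)\|_{-s}\ge\lambda\}$.
\end{proof}

\section{Convergence}
We now prove Theorem \ref{main}.\\

\noindent{\em Uniqueness.} Let $\omega,\omega'$ be two solutions of \eqref{eq}--\eqref{eq0}. We apply Proposition \ref{stab} with $\nu=\nu'=0$ and let $N\to\infty$. It shows that $\omega=\omega'$ almost surely on $\{\tau=T\}$. The probability of this event tends to $1$ as $R\to\infty$.\\

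\noindent{\em Existence.} Let $\omega^\nu$ be the solution of \eqref{visc}. For $0<\nu'\le\nu\le1/K_0$, we apply Proposition \ref{stab} to $\omega^\nu$ and $\omega^{\nu'}$, with $N$ the largest dyadic integer not exceeding $1/\nu$. By \eqref{apriori}, the probability of $\{\tau<T\}$ is at most $\PP(\sup_t\Theta(t)+2m_0>R)$. This is small for large $R$, uniformly in $\nu$ and $\nu'$.

Hence $(\omega^\nu)$ is Cauchy in probability in $C([0,T];H^{-s})$ as $\nu\to0$. Its limit $\omega$ is adapted to the augmented filtration of $u$, and it satisfies $\|\omega(t)\|_{L^p}\le m_0$. Along a subsequence, almost surely, $\omega^\nu\rightharpoonup\omega$ weakly in $L^2((0,T)\times\T^2)$. Along the same subsequence $\B\omega^\nu\to\B\omega$ in $C([0,T];L^2)$, by interpolation between $H^{-s}$ and $L^2$. We can thus pass to the limit in \eqref{visc}, and $\omega$ is a solution. This proves (i).\\

\noindent{\em Stability.} In the setting of (ii), both $\omega$ and $\omega'$ are bounded by $2m$ in $L^p$. We choose $R$ so that $\PP(\sup_t\Theta(t)+4m>R)\le\varepsilon/2$. We apply Proposition \ref{stab}, the viscosity of $\omega$ being $0$ and that of $\omega'$ being $\nu$, and let $N\to\infty$. If $\nu=0$ and $\omega_0'=\omega_0$, there is nothing to prove. Otherwise, we take $\lambda=C(\|\omega_0'-\omega_0\|_{-s}+\sqrt\nu)$ with $C$ so large that the resulting bound is at most $\varepsilon/2$. $\Box$

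\section*{Appendix A}
\begin{proof}[Proof of Lemma \ref{words}]
For $\lambda>0$, let $G_\lambda:=(\lambda-\Delta)^{-1}$. Then $G=c_s\int_0^\infty\lambda^{-s}G_\lambda\,\dd\lambda$ for a constant $c_s>0$. For a matrix field $B$, let $L_B:=-\dv(B\nabla\,\cdot)$. If $v$ is divergence-free and $(\nabla v)_{ij}=\partial_jv_i$, an integration by parts gives
$$A_vL_B=L_{v\star B},\qquad v\star B:=v\cdot\nabla B-(\nabla v)B-B(\nabla v)^{\mathsf T}.$$
Consequently $A_vG_\lambda=-G_\lambda L_{v\star I}G_\lambda$.

Since $A_v$ is a derivation, $\Psi_\lambda:=A_{v_j}\cdots A_{v_1}G_\lambda$ is, for $j\ge1$, a sum of terms
$$\pm\,G_\lambda L_{B_1}G_\lambda\cdots L_{B_r}G_\lambda,\qquad1\le r\le j .$$
At the $i$-th step, each term produces at most $2i$ new ones. In each of them, either a factor $v_i\star I$ is inserted, or one $B_l$ is replaced by $v_i\star B_l$. Before this step, the $B_l$ have degree at most $i(n+2)K_i$. By Bernstein's inequality, the product $\prod_l\|B_l\|_\infty$ is thus multiplied by at most $C\,iK_i\|v_i\|_\infty$.

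The operator $\nabla G_\lambda\dv$ has norm at most $1$ on $L^2$. For a suitable $C_0$ in Definition \ref{word}, we conclude that
$$\Psi_\lambda=G_\lambda\dv\,H_\lambda\nabla G_\lambda,\qquad\|H_\lambda\|_{L^2\to L^2}\le[\Psi].$$
It follows that
$$|\langle\theta,\Psi_\lambda\theta'\rangle|\le[\Psi]\,\|\nabla G_\lambda\theta\|\,\|\nabla G_\lambda\theta'\|,\qquad\|\nabla\Psi_\lambda\theta\|\le[\Psi]\,\|\nabla G_\lambda\theta\| .$$
We integrate these bounds against $c_s\lambda^{-s}\dd\lambda$, using
$$c_s\int_0^\infty\lambda^{-s}\|\nabla G_\lambda\theta\|^2\,\dd\lambda=s\|\theta\|_{-s}^2,\qquad\int_0^\infty\lambda^{-s}\|\nabla G_\lambda\theta_J\|\,\dd\lambda\lesssim J^{1-2s}\|\theta_J\| .$$
This gives \eqref{w1}, which is obvious when $\Psi=G$. Since $\|\nabla G_\lambda\theta_J\|\lesssim J^{-1}\|\theta_J\|$, it also gives \eqref{w2} with $J$ in the denominator.

To obtain $K$ in the denominator, write $\Psi=A_v\Psi'$, so that $\|v\|_\infty[\Psi']\le[\Psi]/K$. We have
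$$\langle\theta_J,\Psi\theta_{J'}\rangle=\langle v\theta_J,\nabla\Psi'\theta_{J'}\rangle+\langle v\theta_{J'},\nabla\Psi'\theta_J\rangle .$$
By \eqref{w1}, this is at most $C\|v\|_\infty[\Psi'](J'^{\,1-2s}+J^{1-2s})\|\theta_J\|\,\|\theta_{J'}\|$ in absolute value. As $s>1/2$, we have $J^{1-2s}\le J'^{\,1-2s}$, and \eqref{w2} follows.

Finally, $\max(J,K)^{-1}\le K^{2s-2}J^{1-2s}$ and $2s-2=-2\sigma+\delta$. Summing \eqref{w2} over $J$ and $J'$ gives \eqref{w3}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{avg}]
With $z_k:=\frac{k^\perp}{|k|}e^{ik\cdot x}$, we have
$$A_{e_k}^2+A_{e_{-k}}^2=A_{z_k}A_{\bar z_k}+A_{\bar z_k}A_{z_k}.$$
The frequency shifts by $k$ and by $-k$ cancel, so $D_K$ does not increase the width. In particular $D_KG$ is a Fourier multiplier.

The shells $K\le K_0$ contribute at most $C_{K_0}\|\theta\|_{-s}^2$, by \eqref{w1}. For the shells $K>N$, we use \eqref{w2} together with $\max(J,K)^{-1}\le K^{-\kappa}J^{\kappa-1}$, where $2\sigma<\kappa<1$. Their contribution is at most $CN^{2\sigma-\kappa}\|\theta\|^2$. It therefore suffices to estimate the symbol $\mathfrak m(q)$ of the full sum $\sum_KD_KG$.

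From $A_v^2G=T_v^2G-2T_vGT_v+GT_v^2$, we compute
$$\mathfrak m(q)=2a^2\sum_{k\ne0,-q}|k|^{2\sigma-4}\,\frac{(k^\perp\cdot q)^2}{|k|^2}\,\big(|q+k|^{-2s}-|q|^{-2s}\big).$$
We apply the inequality $x^s-1\le s(x-1)$ to $x=|q|^2/|q+k|^2$, and we symmetrize in $k$. With $e:=q/|q|$, this gives
$$\mathfrak m(q)\le2sa^2|q|^{2\sigma-2s}\,\Sigma(q),\qquad\Sigma(q):=|q|^{-2}\sum_{y\in|q|^{-1}\Z^2\setminus\{0,\pm e\}}\phi_e(y),$$
where
$$\phi_e(y):=|y|^{2\sigma-4}\,\frac{(y^\perp\cdot e)^2}{|y|^2}\Big(\frac1{2|e+y|^2}+\frac1{2|e-y|^2}-1\Big).$$
The last bracket is $O(|y|^2)$ near $0$, and $|y^\perp\cdot e|\le|y|\,|e\pm y|$. Hence
$$|\phi_e(y)|\lesssim\min(|y|^{2\sigma-2},|y|^{2\sigma-4}).$$
The functions $\phi_e$ are rotations of one another, and $\phi_e$ is continuous outside $\{0,\pm e\}$. The Riemann sums $\Sigma(q)$ are therefore bounded, and they converge to $\int_{\R^2}\phi_e\,\dd y$ as $|q|\to\infty$.

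The Fourier expansion of the Poisson kernel gives
$$\int_0^{2\pi}\frac{\sin^2\vartheta\,\dd\vartheta}{1\pm2r\cos\vartheta+r^2}=\pi\min(1,r^{-2}).$$
Thus
$$\int_{\R^2}\phi_e\,\dd y=\pi\int_1^\infty r^{2\sigma-3}(r^{-2}-1)\,\dd r<0 .$$
We conclude that $\mathfrak m(q)\le-2c_0|q|^{2\sigma-2s}+C|q|^{-2s}$ for some $c_0>0$ and all $q\ne0$.
\end{proof}

\end{document}
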